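\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title[The convex hull of branching Brownian motion]{The convex hull of branching Brownian motion:\\ faces, fluctuations, and a critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the faces of the convex hull of branching Brownian motion (BBM) in $\R^d$. Their number is asymptotic to an explicit multiple of $t^{(d-1)/2}$, the same as for $e^t$ independent Gaussian points. In the plane there are about $2\sqrt{2\pi t}$ vertices. The fluctuation exponent is $\max\{\frac{d-1}4,\frac{d-3}2\}$, and the central limit theorem for Gaussian polytopes extends to BBM if and only if $d\le4$. The main step shows that, up to translation, the local shape of the frontier forgets its early history at rate $t^{-1+o(1)}$.
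\end{abstract}

\maketitle

\section{Introduction}

Branching Brownian motion (BBM) is a basic model of a population that spreads in space. We start from one particle at the origin of $\R^d$, with $d\ge2$. Particles follow independent Brownian motions with generator $\Delta$, and each splits in two at rate $1$. Let $(\F_t)$ be the natural filtration. The convex hull $K_t$ of the particles at time $t$ is a random polytope. Its support function $M_t(\theta)$ is the maximal displacement in direction $\theta\in S^{d-1}$.

Much is known about the size of $K_t$. Biggins~\cite{Big} showed that $K_t/2t$ tends to the unit ball. By work of Bramson~\cite{Bra} and of Lalley and Sellke~\cite{LS}, for fixed $\theta$ the variable
\[
M_t(\theta)-2t+\tfrac32\log t-\log Z_\infty(\theta)
\]
converges to a Gumbel law, where $Z_\infty(\theta)$ is the limit of the derivative martingale. The function $Z_\infty$ is integrable~\cite{SBM}, but Graham, Mytnik, and Ryzhik~\cite{GMR} recently proved that it is nowhere locally bounded. The frontier thus carries a rough and permanent imprint of its past. The particles farthest from the origin are described in~\cite{Mal,KLZ,BKLMZ}, and the cloud around them in~\cite{KZ}. The mean perimeter and area of the hull of the planar trajectories are studied in~\cite{DMRZ}.

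To our knowledge, the first question one asks about a random polytope has remained open for $K_t$: how many faces does it have? We write $f_k$ for the number of $k$-dimensional faces, and fix $0\le k\le d-1$.

For independent points this question goes back to R\'enyi and Sulanke~\cite{RS}. Let $G_t$ be the convex hull of a Poisson process with intensity $(4\pi t)^{-d/2}e^{t-|x|^2/4t}$, which is the mean density of BBM. For this \emph{Gaussian polytope},
\begin{equation}\label{eq:gauss}
\frac{\E f_k(G_t)}{t^{(d-1)/2}}\to c_{d,k}:=\frac{2^d\pi^{\frac{d-1}2}}{\sqrt d}\binom d{k+1}\beta_{k,d-1},
\qquad
\frac{\Var f_k(G_t)}{t^{(d-1)/2}}\to\sigma_{d,k}^2\in(0,\infty).
\end{equation}
Here $\beta_{k,d-1}$ is the internal angle of a regular $(d-1)$-simplex at a $k$-face. The first limit follows from~\cite{AS,BaVi}, and the second is due to Calka and Yukich~\cite{CY}. B\'ar\'any and Vu~\cite{BV} proved a central limit theorem for $f_k(G_t)$ in every dimension.

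Branching changes the logarithmic correction and destroys isotropy. Our first result shows that it does not change the leading face count.

\begin{theorem}\label{thm:LLN}
For every $d\ge2$, we have $t^{-(d-1)/2}f_k(K_t)\to c_{d,k}$ in probability as $t\to\infty$.
\end{theorem}

The fluctuations do feel the branching, but only in high dimension.

\begin{theorem}\label{thm:CLT}
Let $\mu_t$ be a median of $f_k(K_t)$.
\begin{enumerate}
\item[(i)] If $d\le4$, then
\[
\frac{f_k(K_t)-\mu_t}{t^{(d-1)/4}}\Rightarrow\mathcal N(0,\sigma_{d,k}^2).
\]
If $d=2$, one may replace $\mu_t$ by $2\sqrt{2\pi t}$.
\item[(ii)] If $d\ge5$, let $\chi=(d-3)/2$ and $\eps>0$. Then $(f_k(K_t)-\mu_t)/t^{\chi+\eps}\to0$ in probability. For any deterministic $a_t$, the family $(f_k(K_t)-a_t)/t^{\chi-\eps}$ is not tight, and $(f_k(K_t)-a_t)/t^{\chi}$ does not converge to a Gaussian law.
\end{enumerate}
\end{theorem}

In particular, a central limit theorem on the scale $t^{(d-1)/4}$ holds if and only if $d\le4$. We do not identify the limit law when $d\ge5$.

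The critical dimension has a simple heuristic explanation. The early history shifts the frontier by $O(1)$. This changes its radius by a relative amount $1/t$, and hence the face count by $t^{(d-3)/2}$. Local noise contributes $t^{(d-1)/4}$, and the two are equal when $d=5$. The difficulty is to show that the past has no larger effect. Indeed, $Z_\infty$ is very irregular, and the derivative martingale converges only at rate about $t^{-1/2}$~\cite{MP}.

Our main tool addresses this point. A \emph{$\delta$-local observable} is a measurable function $\Phi$ of a polytope, with values in $[0,1]$, that is invariant under translations and depends only on the restriction of the support function to one fixed spherical cap of radius $t^{\delta-1/2}$.

\begin{theorem}\label{thm:local}
For every $\eps>0$ there is $\delta>0$ such that the following hold for all large $t$ and all $\delta$-local observables $\Phi$.
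\begin{enumerate}
\item[(i)] For $1\le\sigma\le t$, we have $\big\|\E[\Phi(K_t)\mid\F_\sigma]-\E\Phi(K_t)\big\|_{L^2}\le t^{\eps}\sigma/t$.
\item[(ii)] If $\Phi$ is also invariant under dilations, then $|\E\Phi(K_t)-\E\Phi(G_t)|\le t^{\eps-1/3}$.
\end{enumerate}
\end{theorem}

Part (i) complements~\cite{GMR}: the position of the frontier remembers the past forever, while its local shape forgets quickly.

To prove (i), we study the effect of inserting one particle. This effect nearly solves a heat equation in a half-space, and we combine this fact with an iteration of Campanato type. Comparison with a Dirichlet heat equation is a standard device for the Fisher--KPP equation~\cite{HNRR}, and the $1/t$ rate has an analogue for the shape of one-dimensional fronts~\cite{Gra}. Part (ii) uses the principle that extremal particles are either close relatives or almost unrelated~\cite{ABK,BKLMZ,KZ}. Our a priori bound on local face counts is in the spirit of smoothed analysis~\cite{DGGT}.

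\subsection*{Organization}
Section~\ref{sec:outline} reduces the face count to local observables and deduces Theorems~\ref{thm:LLN} and~\ref{thm:CLT}. Section~\ref{sec:loc} justifies the reduction. Sections~\ref{sec:memory} and~\ref{sec:poisson} prove the two parts of Theorem~\ref{thm:local}. An appendix collects estimates on $G_t$.

\section{Proof outline}\label{sec:outline}

\subsection{Conventions and standard estimates}

Throughout, $n=d-1$, $\ell=\log t$, $\hat x=x/|x|$, and $t$ is large. A quantity is \emph{negligible} if it is $O(t^{-A})$ for every $A$, uniformly in the other parameters. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $d\theta$ for the uniform probability measure on the sphere and $\Gamma(\theta,\rho)=\{\phi\in S^{d-1}:|\phi-\theta|<\rho\}$. A finite set $\omega$ has support function $h_\omega(\phi)=\max_{x\in\omega}\phi\cdot x$, and we identify $\omega$ with its hull when we evaluate observables. Finally, $B$ is a Brownian motion with generator $\Delta$. First moments are computed with the many-to-one formula.

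Set
\[
q_u(x)=\P(M_u(\theta)>x),\qquad m_u=2u-\tfrac32\log(1+u),\qquad\gamma(w)=(1+w_+)e^{-w_+}.
\]
The function $\gamma$ is nonincreasing, and $\gamma(w-x)\le e^x\gamma(w)$ for $x\ge0$. We use the following classical bounds; see~\cite{Bra,Rob} and~\cite[Lemma~2.8]{CHL}:
\begin{align}
&q_u(m_u+w)\le C\gamma(w),\quad 1-q_u(m_u-w)\le Ce^{-cw}&&(u\ge0,\ w\in\R),\label{eq:tails}\\
&q_u(m_u+w)\ge c\gamma(w)&&(1\le w\le\sqrt u).\label{eq:lower}
\end{align}

We also need three geometric facts. First,
\begin{equation}\label{eq:laplace}
\int e^{\phi\cdot y}\,d\phi\ge c(1+\rho)^{-n/2}e^\rho\qquad\text{if }|y|\ge\rho\ge0.
\end{equation}
Second, since $|x|-\phi\cdot x=|x||\hat x-\phi|^2/2$,
\begin{equation}\label{eq:cap}
|\hat x-\phi|\le3\ell/\sqrt t\qquad\text{if }\phi\cdot x\ge t\text{ and }|x|-\phi\cdot x\le3\ell^2.
\end{equation}
Third, let $1\le\lambda\le t^{1/4}$ and $0\le r\le3t$, and let $\omega$ be a BBM started at $y$ and run for time $u$. Then
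\begin{equation}\label{eq:reach}
\P\big(h_\omega\ge r\text{ somewhere on }\Gamma(\theta,\lambda/\sqrt t)\big)
\le C\lambda^n\gamma\Big(r-m_u-\sup_{\phi\in\Gamma(\theta,2\lambda/\sqrt t)}\phi\cdot y\Big).
\end{equation}
To see this, triangulate the cap at mesh $t^{-1/2}$. Each direction is a nonnegative combination of vertices, with coefficients of sum at most $1+C/t$. So $h_\omega\ge r-C$ at one of $O(\lambda^n)$ vertices, and \eqref{eq:tails} applies.

\subsection{Local face counts}

The \emph{normal region} of a face is the set of its unit outer normals. Its \emph{center} is the center of the smallest cap that contains it. Consider the $k$-faces of the hull of $\omega$ whose normal region has diameter at most $\ell^2/\sqrt t$ and center in $\Gamma(\theta,t^{-1/2})$. Let $N_\theta(\omega)$ be their number, truncated at $\ell^{C_0}$ for a large constant $C_0(d)$. We set $N_\theta(\emptyset)=0$.

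The count $N_\theta$ is invariant under translations and dilations. It depends only on the support function on $\Gamma(\theta,2\ell^2/\sqrt t)$. So $\ell^{-C_0}N_\theta$ is $\delta$-local for every $\delta>0$. Let $1/\nu_t\asymp t^{-n/2}$ be the measure of $\Gamma(\theta,t^{-1/2})$, and define
\[
F(\omega)=\nu_t\int N_\theta(\omega)\,d\theta.
\]
Let $\omega_\theta^\sigma$ be the set of particles at time $t$ whose ancestor at time $\sigma$ lies within $\ell^3\sqrt\sigma$ of $2\sigma\theta$.

\begin{proposition}\label{prop:loc}
W.o.p., $f_k(K_t)=F(K_t)$ and $N_\theta(K_t)=N_\theta(\omega_\theta^\sigma)$ for all $\theta$ and all $\sigma\in[1,t]$.
\end{proposition}

Given $\F_\sigma$, the sets $\omega^\sigma_\theta$ and $\omega^\sigma_{\theta'}$ are independent when $|\theta-\theta'|>\ell^3/\sqrt\sigma$. The appendix gives the corresponding facts for $G_t$.

\begin{lemma}\label{lem:gauss}
The mean and variance of $F(G_t)$ differ negligibly from those of $f_k(G_t)$. If $|\theta-\theta'|\ge\ell^3/\sqrt t$, then $\Cov(N_\theta(G_t),N_{\theta'}(G_t))$ is negligible. If $d=2$, then $\E f_k(G_t)=2\sqrt{2\pi t}+o(1)$.
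\end{lemma}

\subsection{Proofs of main results}

We now assume Theorem~\ref{thm:local}, Proposition~\ref{prop:loc}, and Lemma~\ref{lem:gauss}. Write $N_\theta=N_\theta(K_t)$, $F=F(K_t)$, and $V^\sigma_\theta=\E[N_\theta\mid\F_\sigma]-\E N_\theta$. Theorem~\ref{thm:local} gives
\begin{equation}\label{eq:V}
\|V_\theta^\sigma\|_{L^2}\le t^{o(1)}\sigma/t,\qquad|\E F-\E f_k(G_t)|\le t^{n/2-1/3+o(1)}.
\end{equation}

\begin{lemma}\label{lem:cov}
Let $A=\sqrt t\,|\theta-\theta'|$ and $1\le s\le t$. Each of
\[
|\Cov(N_\theta,N_{\theta'})|,\qquad|\E V^s_\theta V^s_{\theta'}|,\qquad\E|\Cov(N_\theta,N_{\theta'}\mid\F_s)|
\]
is at most $t^{o(1)}(1+A)^{-4}$.
\end{lemma}

\begin{proof}
We may assume $A\ge\ell^4$. Put $\sigma=\ell^7t/A^2\in[1,t]$. By Proposition~\ref{prop:loc}, the conditional covariance given $\F_{\sigma'}$ is negligible in $L^1$ for each $\sigma'\in[\sigma,t]$. If $s\le\sigma$, condition on $\F_\sigma$. All three bounds then follow from $\|V^s_\theta\|_{L^2}\le\|V^\sigma_\theta\|_{L^2}\le t^{o(1)}A^{-2}$. If $s\ge\sigma$, the third quantity is negligible, so the second differs negligibly from the first.
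\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LLN}]
Integrating Lemma~\ref{lem:cov} over $\theta$ and $\theta'$,
\begin{equation}\label{eq:var}
\Var F\le t^{n/2+o(1)}\int_0^{2\sqrt t}\frac{A^{n-1}\,dA}{(1+A)^4}\le t^{o(1)}\big(t^{n/2}+t^{n-2}\big).
\end{equation}
This is $o(t^n)$. The theorem follows from \eqref{eq:V}, \eqref{eq:gauss}, and Proposition~\ref{prop:loc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT}(i)]
Here $n\le3$. Let $s=t^{9/10}$. By \eqref{eq:V} and Lemma~\ref{lem:cov},
\begin{equation}\label{eq:early}
\Var\E[F\mid\F_s]\le t^{n/2+o(1)}\int_0^\infty\min\{s/t,A^{-2}\}^2A^{n-1}\,dA=o(t^{n/2}).
\end{equation}

Next we compare $\Var(F\mid\F_s)$ with $\Var F(G_t)$. Use Theorem~\ref{thm:local} with $\eps=1/100$ and $\delta\le1/100$. When $A\le t^\delta/2$, it applies to $N_\theta$, $N_{\theta'}$, and their product. So
\[
\E\big|\Cov(N_\theta,N_{\theta'}\mid\F_s)-\Cov(N_\theta(G_t),N_{\theta'}(G_t))\big|\le t^{-9/100+o(1)}.
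\]
These pairs contribute an error of at most $t^{n/2+n\delta-9/100+o(1)}$. By Lemmas~\ref{lem:gauss} and~\ref{lem:cov}, the other pairs contribute at most $t^{n/2-\delta+o(1)}$. Hence $t^{-n/2}\Var(F\mid\F_s)\to\sigma_{d,k}^2$ in probability.

We now use a theorem of Janson~\cite[Theorem~2]{Jan}. Consider a sum, with variance $v^2$, of $N$ variables bounded by $b$ whose dependency graph has maximal degree $D\ge1$. The standardized sum is asymptotically normal if $(N/D)^{1/m}Db/v\to0$ for some fixed integer $m$.

Partition the sphere into $O(t^{n/2})$ cells $Q$ of diameter at most $t^{-1/2}$, and consider the variables $\nu_t\int_QN_\theta(\omega_\theta^s)\,d\theta$. Their sum equals $F$ w.o.p. Given $\F_s$, we have $b=t^{o(1)}$ and $D\le t^{n/20+o(1)}$, while $v/t^{n/4}\to\sigma_{d,k}$ in probability. We apply Janson's theorem conditionally, along subsequences on which this convergence is almost sure. Together with \eqref{eq:early}, this gives
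\[
t^{-n/4}\big(f_k(K_t)-\E F\big)\Rightarrow\mathcal N(0,\sigma_{d,k}^2).
\]
It follows that $\mu_t=\E F+o(t^{n/4})$. When $d=2$, \eqref{eq:V} and Lemma~\ref{lem:gauss} give $|\E F-2\sqrt{2\pi t}|\le t^{1/6+o(1)}=o(t^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT}(ii)]
Now $n\ge4$ and $\chi=n/2-1$. The upper bound follows from \eqref{eq:var}.

With probability $e^{-1}$, there is no branching before time $1$. On this event, $K_t$ is a translate of a copy of $K_{t-1}$. So for every interval $I$,
\begin{equation}\label{eq:dom}
\P(f_k(K_t)\in I)\ge e^{-1}\P(f_k(K_{t-1})\in I).
\end{equation}
Suppose $(f_k(K_t)-a_t)/t^{\chi'}$ is tight for some $\chi'\in[0,\chi]$. Then \eqref{eq:dom} forces $|a_t-a_{t-1}|\le Ct^{\chi'}$. Theorem~\ref{thm:LLN} gives $a_t\sim c_{d,k}t^{\chi+1}$. Summing over integers, we find that $\chi'=\chi$, and that $(a_t-a_{t-1})/t^\chi\to b\in(0,\infty)$ along a subsequence.

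By \eqref{eq:dom}, a limit law with distribution function $\mathcal D$ must then satisfy $\mathcal D(x-b)\ge e^{-1}\mathcal D(x)$ for all $x$. Its left tail decays at most exponentially, so it is not Gaussian.
\end{proof}

\section{Localization: the proof of Proposition~\ref{prop:loc}}\label{sec:loc}

Call a particle at time $t$, with path $X$, \emph{straight} if
\[
\big|X_\sigma-\tfrac\sigma tX_t\big|\le\ell^2\sqrt{1+\min\{\sigma,t-\sigma\}}\qquad\text{for all }\sigma\le t.
\]
Given its endpoint, a Brownian path fails to be straight with probability at most $Cte^{-c\ell^4}$.

By \eqref{eq:laplace}, the expected number of particles of norm at least $2t+z$ is at most $t^Ce^{-z}$ for $|z|\le t$. So w.o.p.\ no particle has norm above $2t+\ell^2$, and all particles of norm at least $2t-\ell^2$ are straight. Applying \eqref{eq:tails} on a net of mesh $1/t$, we also find $\min_\theta M_t(\theta)\ge2t-\ell^2$ w.o.p.

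Suppose these events hold. By \eqref{eq:cap}, every normal region has diameter at most $6\ell/\sqrt t$. A particle that is maximal in a direction of $\Gamma(\theta,2\ell^2/\sqrt t)$ lies within $C\ell^2\sqrt t$ of $2t\theta$. Being straight, it belongs to $\omega^\sigma_\theta$. This proves the second assertion. For the first, it remains to show that the truncation in $N_\theta$ is inactive.

\begin{lemma}\label{lem:crowd}
Fix $\phi$ and $j$ with $|j-2t|\le2\ell^2$. It is negligibly likely that $M_t(\phi)\le j$ while more than $\ell^6$ particles satisfy $\phi\cdot X_t\ge j-2\ell^{-2}$.
\end{lemma}

\begin{proof}
We project on $\phi$. Consider the particles above $2t-3\ell^2$ that moved more than $\ell^2$ during $[t-1,t]$, or whose ancestor at time $t-1$ has more than $\ell^3$ descendants. Their expected number is at most $Ce^{3\ell^2}(e^{-c\ell^4}+e^{-c\ell^3})$. So we may ignore them.

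Condition on $\F_{t-1}$, and consider the particles $a$ above $j-2\ell^2$ at that time. Let $\pi_a$ be the probability that $a$ has a descendant at or above $j-2\ell^{-2}$, and $\pi_a'$ the probability that it has one above $j$. If $a$ is at height $j-b$, then $b\le2\ell^2$, so
\[
\pi_a\le e\,\P(\phi\cdot B_1\ge b-2\ell^{-2})\le C\,\P(\phi\cdot B_1>b)\le C\pi_a'.
\]
If $\sum\pi_a'\ge\ell^2$, then $M_t(\phi)\le j$ has conditional probability at most $e^{-\ell^2}$. Otherwise $\sum\pi_a\le C\ell^2$. By a Chernoff bound, w.o.p.\ at most $\ell^3$ of the particles $a$ have a descendant at or above $j-2\ell^{-2}$.
\end{proof}

Apply the lemma to all $j\in\ell^{-2}\mathbb Z$ in this range, and to all $\phi'$ in a net of mesh $\ell^{-4}t^{-1/2}$. Let $\phi'$ be the net point closest to $\phi$. By \eqref{eq:cap}, $|(\phi-\phi')\cdot x|\le C\ell^{-3}$ for each particle $x$ that is maximal in direction $\phi$ or $\phi'$. So every maximizer in direction $\phi$ is within $\ell^{-2}$ of maximal in direction $\phi'$. Hence w.o.p.\ at most $C\ell^{6+6n}$ particles are maximal in some direction of any cap of radius $2\ell^2/\sqrt t$. A $k$-face is determined by $k+1$ of its vertices, so the truncation is inactive when $C_0$ is large. This proves Proposition~\ref{prop:loc}.

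\section{Loss of memory: the proof of the first part of Theorem~\ref{thm:local}}\label{sec:memory}

Let $\Phi$ be a $\delta$-local observable with cap $\Gamma=\Gamma(e_1,t^{\delta-1/2})$. A \emph{configuration} $\eta$ is a finite nonempty multiset in $\R^d$. Let $\Psi_u(\eta)$ be the mean of $\Phi$ for a BBM started from $\eta$ and run for time $u$. This function is invariant under translations of $\eta$.

We write $\eta_\tau$ for the configuration at time $\tau$, seen in the frame that moves with velocity $2e_1$. Points are written $a=(a_1,a^\perp)$. Define
\[
W(\eta)=\sum_{a\in\eta}e^{a_1},\qquad W^D(\eta)=\sum_{a\in\eta}e^{a_1+|a|/D}.
\]
In this frame, the many-to-one formula for sums weighted by $e^{a_1}$ involves a Brownian motion without drift.

Let $\C(D)$ be the class of configurations that have a translate with $W=1$ and $W^D\le2$. We call such a translate \emph{normalized}. The \emph{entropy} $H(\eta)$ is the Shannon entropy of the weights $e^{a_1}/W$. In normalized position it equals $\sum|a_1|e^{a_1}$, which is at most $D$ by Jensen's inequality. For $1\le D\le\sqrt t$, define the nondecreasing function
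\[
\osc(D)=\sup\big\{|\Psi_u(\eta)-\Psi_u(\eta')|:\ \eta,\eta'\in\C(D),\ t-D^2\le u\le t\big\}.
\]

\begin{proposition}\label{prop:osc}
For every $\eps>0$ there is $\delta>0$ such that $\osc(D)\le t^\eps D^2/t$ for all large $t$, uniformly in $D$ and $\Phi$.
\end{proposition}

By Lemma~\ref{lem:spread} below, the BBM at time $\sigma\ge1$ lies in $\C(\ell^3\sqrt\sigma)$ w.o.p. So the proposition implies Theorem~\ref{thm:local}(i), which is trivial when $\ell^6\sigma>t$.

\subsection{Evolution of configurations}

\begin{lemma}\label{lem:spread}
Let $1\le D\le\sqrt t$.
\begin{enumerate}
\item[(a)] If $W(\eta)\ge e^{-3\ell^2}$ and $W^D(\eta)\le e^{3\ell^2}$, then $\eta\in\C(\ell^3D)$.
\item[(b)] If $W(\eta)\ge e^{-\ell^2}$, $W^D(\eta)\le e^{\ell^2}$, and $\tau\le D^2$, then w.o.p.\ $W(\eta_\tau)\ge e^{-2\ell^2}$ and $W^D(\eta_\tau)\le e^{2\ell^2}$.
\item[(c)] There is a universal $c_0\in(0,1/10]$ with the following property. If $\eps>0$ is fixed, $D\ge t^\eps$, and $\eta\in\C(D)$, then $\P(H(\eta_{D^2})<D^{c_0})\le D^{-c_0}$ for large $t$.
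\end{enumerate}
\end{lemma}

\begin{proof}
(a) Translate along $e_1$ by at most $3\ell^2$ so that $W=1$. Then $W^D\le e^{9\ell^2}$, and Jensen's inequality gives $W^{\ell^3D}\le e^{9/\ell}\le2$.

(b) The upper bound follows from $\E W^D(\eta_\tau)\le CW^D(\eta)$. For the lower bound, let $W_\tau$ denote $W(\eta_\tau)$ when $\eta=\{0\}$, and let $\mathcal L$ be its Laplace transform. Jensen's inequality gives $\mathcal L(w\lambda)\le\mathcal L(\lambda)^w$ for $w\le1$. So $W(\eta_\tau)/W(\eta)$ has Laplace transform at most $\mathcal L$, and
\begin{equation}\label{eq:transfer}
\P\big(W(\eta_\tau)\le xW(\eta)\big)\le e\,\mathcal L(1/x)\le e\,\P(W_\tau\le\ell^2x)+e^{1-\ell^2}.
\end{equation}
Take $x=e^{-\ell^2}$, and use $W_\tau\ge e^{M_\tau(e_1)-2\tau}$ and \eqref{eq:tails}.

(c) Let $S=D^2$, and start first from $\{0\}$. By a first moment, w.o.p.\ the particles $b$ at time $S$ satisfy $\sum(1+|b_1|)e^{b_1}\le2\ell\sqrt S\,W_S+t^{-1}$. Suppose this holds and $W_S\le S^{-0.6}$. With $x=0.05\log S$, \eqref{eq:tails} gives
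\[
\P\big(M_{2S}(e_1)>m_{2S}-x\mid\F_S\big)\le Ce^x\sum(1+|b_1|)e^{b_1}\le\tfrac12.
\]
The lower tail bound in \eqref{eq:tails} therefore yields $\P(W_S\le S^{-0.6})\le CS^{-c}$. By \eqref{eq:transfer}, every normalized $\eta$ satisfies $W(\eta_S)\ge S^{-0.7}$ outside an event of probability $CS^{-c}$.

By Doob's inequality for $W(\eta_\tau)$, w.o.p.\ no particle ever reaches $b_1=\ell^2$. Consider the particles at time $S$ that have not done so and satisfy $b_1\ge-S^{0.1}$. By the reflection principle, their expected total weight is at most
\[
C\sum_{a\in\eta}e^{a_1}(|a_1|+\ell^2)(S^{0.1}+\ell^2)^2S^{-3/2}\le CS^{-0.8}.
\]
So outside an event of probability $CS^{-c}$, half the weight of $\eta_S$ lies in $\{b_1<-S^{0.1}\}$ and $W(\eta_S)\ge S^{-0.7}$. Then $H(\eta_S)\ge S^{0.1}/3$.
\end{proof}

\subsection{The contraction}

Fix $\eps\in(0,1/10)$, $\kappa=c_0\eps$, and $\delta<\eps/4$. From now on, $f\preceq g$ means that $f\le t^{C\delta}g$ for large $t$, with $C$ depending only on $d$.

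\begin{lemma}\label{lem:step}
Suppose $D\ge t^\eps$ and $T:=t^\kappa D^2\le t^{1-\eps}$. Then
\[
\osc(D)\preceq t^{-\kappa}\Theta,\qquad\text{where }\Theta=\osc(\ell^3\sqrt T)+t^{-10}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:osc}]
Let $\mathcal G(D)=\max\{1,t\osc(D)/D^2\}$. The lemma gives $\mathcal G(D)\le t^{C\delta}\mathcal G(\ell^3t^{\kappa/2}D)$. Start from $D\ge t^\eps$. After at most $1/\kappa$ steps we reach $D^2>t^{1-\eps-\kappa}$, where $\mathcal G\le t^{2\eps}$ because $\osc\le1$. So $\mathcal G(D)\le t^{2\eps+C\delta/\kappa}$, which is at most $t^{3\eps}$ for small $\delta$. By monotonicity, $\osc(D)\le t^{5\eps}D^2/t$ for all $D\ge1$. As $\eps$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Run two configurations in $\C(D)$ for time $D^2$. By Lemma~\ref{lem:spread}, both then lie in $\C(\ell^3D)$ w.o.p. Both have entropy at least $t^\kappa$ outside an event of probability $2t^{-\kappa}$. On that event we bound the difference of their $\Psi$ values by $\Theta$. It thus suffices to prove
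\begin{equation}\label{eq:goal}
|\Psi_u(\eta)-\Psi_u(\eta')|\preceq t^{-\kappa}\Theta
\end{equation}
when $\eta,\eta'\in\C(\ell^3D)$ have entropy at least $t^\kappa$ and $t-2D^2\le u\le t$.

\smallskip\noindent\emph{Step 1: Alignment.}
Put $\eta$ in normalized position, and label a particle \emph{far} if $|a|>\ell^5D$. The far particles have $\sum e^{a_1+|a|/(2\ell^3D)}\le2e^{-\ell^2/2}$.

Let $z_a=-a_1-\ell^2$. After a translation by $-xe_1$ with $x\ge0$, the sum of $(z_a)_+e^{a_1}$ over the other particles lies between $e^{-x}t^\kappa/2$ and $e^{-x}(\ell^3D+x)$. We choose $x\le\ell$ to make it equal to $1$. The particles that are not far are now called \emph{deep} if $z_a>0$, and \emph{shallow} otherwise. After a transverse translation by at most $\ell^5D$, we have
\begin{equation}\label{eq:align}
\sum_{\text{deep}}z_ae^{a_1}=1,\qquad\sum_{\text{deep}}z_ae^{a_1}a^\perp=0,\qquad W(\eta)\le2t^{-\kappa}.
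\end{equation}
Let $D_*=\ell^6D\ll\sqrt T$. Deep and shallow particles satisfy $|a|\le D_*$ and $a_1\le0$, and the far particles have negligible $W^{D_*}$. We align $\eta'$ in the same way.

For $\alpha\in[0,1]$, let $\zeta^\alpha$ be a Poisson process whose intensity gives mass $1-\alpha$ to each deep particle of $\eta$ and mass $\alpha$ to each deep particle of $\eta'$.

\smallskip\noindent\emph{Step 2: Truncation.}
Let $r=m_u-\ell^{2/3}$, and define
\[
\hat\Phi(\omega)=\Phi(\omega)\mathbf 1\{h_\omega>r\text{ on }\Gamma\},\qquad\hat\Phi(\emptyset)=0.
\]
Here $\omega$ is the population at time $u$, in the fixed frame.

For $\phi\in\Gamma$ and deep $a$, we have $|\phi\cdot a-a_1|\le1$. By \eqref{eq:lower} and \eqref{eq:align}, the probability that no descendant of a deep particle exceeds $r+1$ in direction $\phi$ is at most $\exp(-ce^{\ell^{2/3}})$. The same bound holds for the descendants of $\zeta^\alpha$. These descendants lie within $10t$ of the origin w.o.p., so a net of mesh $t^{-2}$ gives $h_\omega>r$ on all of $\Gamma$. Hence $\hat\Phi=\Phi$ w.o.p.\ whenever the initial configuration contains $\zeta^\alpha$ or the deep part of $\eta$ or $\eta'$, whatever else is added.

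Call a particle \emph{relevant} if the support function of its descendants exceeds $r$ somewhere on $\Gamma$. Deleting an irrelevant particle and its descendants does not change $\hat\Phi$. Consider a particle at time $\tau\le T$ at position $a$ in the moving frame. Since $2t^{\delta-1/2}\le T^{-1/2}$, \eqref{eq:reach} shows that it is relevant with probability at most
\[
p(a):=t^{(n+1)\delta}(1+|a_1|)e^{a_1+|a|/\sqrt T}.
\]
The sum of $p$ over the far particles is negligible, so we delete them. The sum of $p^2$ over the deep particles is also negligible. By Le Cam's inequality, applied to the relevant ones, we may replace the deep part of $\eta$ by $\zeta^0$ and that of $\eta'$ by $\zeta^1$.

\smallskip\noindent\emph{Step 3: The effect of one particle.}
Let the initial configuration $\zeta$ consist of $\zeta^\alpha$ and any fixed set of shallow particles. Fix $\tau\le T$ and a point $a$. Let $f(j)$ be the mean of $\hat\Phi$ when $j$ extra particles are inserted at $a$ at time $\tau$. Define
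\[
U(\tau,a)=f(1)-f(0).
\]
Write $f_i$ for the $i$th forward difference of $f$ at $0$. It is the mean of an alternating sum of $2^i$ terms, which vanishes unless all $i$ extra particles are relevant. So $|f_i|\le(2p(a))^i$. We claim that
\begin{equation}\label{eq:U}
|U(\tau,a)|\preceq\Theta\,(1+|a_1|)e^{a_1+2|a|/\sqrt T}\qquad\text{for }a_1\le0.
\end{equation}
If $|a|>\ell^2\sqrt T$, this follows from $|U|\le2p$ and $\Theta\ge t^{-10}$. Assume now that $|a|\le\ell^2\sqrt T$.

The weight $W(\zeta^\alpha)$ has mean at least $1/D_*$ and variance at most $e^{-\ell^2}$, and $\E W^{\sqrt T}(\zeta)\le C$. So w.o.p.\ $\zeta$ satisfies the hypothesis of Lemma~\ref{lem:spread}(b) with $\sqrt T$ in place of $D$. By parts (a) and (b), the configuration at time $\tau$ lies in $\C(\ell^3\sqrt T)$ w.o.p., even after $j$ insertions, provided $je^{a_1+|a|/\sqrt T}\le e^{2\ell^2}$. For such $j$, Step 2 and the Markov property give
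\begin{equation}\label{eq:flat}
|f(j)-f(0)|\le\Theta.
\end{equation}
If $p(a)\ge t^{-2\delta}$, the case $j=1$ proves \eqref{eq:U}.

Otherwise, let $j_0=\lfloor t^{-\delta}/p(a)\rfloor$ and $i_0=\lceil11/\delta\rceil$. Newton's formula reads $f(j)-f(0)=\sum_{i\ge1}\binom jif_i$. For $j\le i_0j_0$, the terms with $i>i_0$ total at most $t^{-10}$. Thus the polynomial $P(j)=\sum_{i=1}^{i_0}\binom jif_i$ vanishes at $0$, and by \eqref{eq:flat} it is bounded by $2\Theta$ at $j_0,2j_0,\dots,i_0j_0$. Lagrange interpolation gives
\[
|U|=|P(1)|\le C(i_0)\Theta/j_0\preceq\Theta\,p(a).
\]
This proves \eqref{eq:U}.

\smallskip\noindent\emph{Step 4: A heat equation.}
Decomposing at the first branching of the inserted particle, we see that $U$ is a bounded mild solution of
\[
\partial_\tau U+\Delta U-2\partial_1U+U+f_2=0.
\]
So $\tilde U=e^{-a_1}U$ satisfies $\partial_\tau\tilde U+\Delta\tilde U=-e^{-a_1}f_2$.

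Let $a$ be deep. Represent $\tilde U(0,a)$ using the path $a+B$, stopped at time $T$ or on leaving the half-space $\{z>0\}$. In this half-space $|e^{-a_1}f_2|\le4e^{-a_1}p^2$, whose contribution is negligible. By \eqref{eq:U}, the lateral boundary contributes $\preceq\Theta$. The remaining term is $\int_{z_b>0}\mathcal K(a,b)\tilde U(T,b)\,db$, where
\[
\mathcal K(a,b)=2(4\pi T)^{-d/2}\exp\Big(-\frac{z_a^2+z_b^2+|a^\perp-b^\perp|^2}{4T}\Big)\sinh\frac{z_az_b}{2T}.
\]
Since $|a|\le D_*\le\sqrt T$, Taylor expansion in $a$ gives
\[
\mathcal K(a,b)=(4\pi T)^{-d/2}e^{-(z_b^2+|b^\perp|^2)/4T}\,\frac{z_az_b}T
\Big[1+\frac{a^\perp\cdot b^\perp}{2T}+O\Big(\frac{D_*^2}Te^{C|b|/\sqrt T}\Big)\Big].
\]
We integrate this against $\tilde U(T,\cdot)$ and use \eqref{eq:U}. We obtain $\xi_0\in\R$ and $\xi_1\in\R^n$, independent of $a$, such that
\begin{equation}\label{eq:taylor}
\big|\tilde U(0,a)-z_a(\xi_0+\xi_1\cdot a^\perp)\big|\preceq\Theta\,(1+z_aD_*^2/T).
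\end{equation}

\smallskip\noindent\emph{Step 5: Interpolation.}
Remove the shallow particles of $\eta$ and $\eta'$ one at a time. By \eqref{eq:U} and \eqref{eq:align}, the total change in $\E\hat\Phi$ is $\preceq t^{-\kappa}\Theta$.

It remains to compare $\zeta^0$ with $\zeta^1$. For the initial configuration $\zeta^\alpha$,
\[
\frac d{d\alpha}\E\hat\Phi=\sum_{a\in\eta'\text{ deep}}e^{a_1}\tilde U(0,a)-\sum_{a\in\eta\text{ deep}}e^{a_1}\tilde U(0,a).
\]
By \eqref{eq:align} and \eqref{eq:taylor}, each sum equals $\xi_0$ up to an error $\preceq\Theta(t^{-\kappa}+D_*^2/T)\preceq t^{-\kappa}\Theta$. The leading terms cancel, and integration in $\alpha$ proves \eqref{eq:goal}.
\end{proof}

\section{Gaussian comparison: the proof of the second part of Theorem~\ref{thm:local}}\label{sec:poisson}

Proposition~\ref{prop:osc} lets us choose a convenient initial condition. Set
\[
D=t^{1/3},\qquad L=m_t+D,\qquad J=1/q_t(L)\asymp e^D/D.
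\]
Start a Poisson number of particles, with mean $J$, at the origin. Let $\omega$ be the population at time $t$. This initial configuration lies in $\C(2D)$ w.o.p., so $|\E\Phi(\omega)-\E\Phi(K_t)|\le5t^{\eps-1/3}$. Since $\eps$ is arbitrary and $\delta$ can be decreased, it suffices to prove
\begin{equation}\label{eq:goal2}
|\E\Phi(\omega)-\E\Phi(G_t)|\preceq1/D.
\end{equation}
Let $\Gamma=\Gamma(\theta,t^{\delta-1/2})$ be the cap of $\Phi$. Define $r=L-\ell^{2/3}$, $R=2t+D+\ell^2$, and the window
\[
\W=\{x:\ r\le|x|\le R,\ |\hat x-\theta|<2t^{\delta-1/2}\}.
\]

\subsection{Champions}

The \emph{clan} of a particle is the set of its descendants at time $t$. A member $x$ is a \emph{champion} of the clan if $\hat x\cdot x'\le|x|$ for all members $x'$. The member farthest from the origin is always a champion. Champions are useful because their intensity is explicit. Let $g_u=-\partial_xq_u$ be the density of the one-dimensional maximum.

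\begin{lemma}\label{lem:champ}
The champions of the clan of a particle at position $y$ at time $t-u$ have intensity
\[
\Lambda_{u,y}(x)=(4\pi u)^{-n/2}e^{-|y-(\hat x\cdot y)\hat x|^2/4u}\,g_u(|x|-\hat x\cdot y).
\]
Moreover, $g_u(m_u+w)\le C(1+u^{-1/2})\gamma(w)$, and
\begin{equation}\label{eq:exp}
Jg_t(\rho)=e^{L-\rho}\big(1+O(\ell^2/D)\big)\qquad\text{for }\rho\in[r,R].
\end{equation}
\end{lemma}

\begin{proof}
Fix $\phi$. By the many-to-one formula, the member that is maximal in direction $\phi$ has density $e^u(4\pi u)^{-d/2}e^{-|x-y|^2/4u}\pi(x,\phi)$. Here $\pi(x,\phi)$ is the probability that a spine ending at $x$ is maximal, and it is continuous in both arguments. The intensity of champions is the same expression at $\phi=\hat x$. On the other hand, given the genealogy, the components along $\phi$ and $\phi^\perp$ are independent. So this density is $g_u(\phi\cdot(x-y))$ times the Gaussian density of the transverse displacement. This gives the formula for $\Lambda_{u,y}$.

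For $u\le2$, we bound $g_u$ by the mean particle density. For $u\ge2$, we use the equation $\partial_uq=\partial_x^2q+q-q^2$, the interior gradient estimate, and \eqref{eq:tails}.

Finally, $v(u,z)=e^zg_u(2u+z)$ solves $\partial_uv=\partial_z^2v-2q_u(2u+z)v$. When $u\in[t/2,t]$ and $z\in[D/4,3D]$, we have $v\le CDt^{-3/2}$ and $q_u(2u+z)\le e^{-D/4}$. The gradient estimate on cylinders of radius $D/4$ gives $|\partial_zv(t,z)|\le Ct^{-3/2}$ for $z\in[D/2,2D]$. With $z_0=L-2t$, it follows that
\[
q_t(L)=\int_{z_0}^\infty e^{-z}v(t,z)\,dz=e^{-z_0}\big(v(t,z_0)+O(t^{-3/2})\big).
\]
Since $e^{z_0}q_t(L)\asymp Dt^{-3/2}$, \eqref{eq:exp} follows.
\end{proof}

Call a particle \emph{tame} if its path has satisfied $|X_\sigma|<2\sigma+D+\ell^2$ at all times so far. Call a particle at time $t$ \emph{good} if it is tame and straight.

Apply \eqref{eq:laplace} to the martingale $\sum\int e^{\phi\cdot X_\sigma-2\sigma}d\phi$. The expected number of first violations of tameness before time $t$ is then at most $Jt^Ce^{-D-\ell^2}$, which is negligible. Any clan has on average at most $t^C$ champions in $\W$. Also, the expected number of particles in $\omega$ of norm at least $r$ is at most $t^C$. We draw two conclusions:
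\begin{itemize}
\item w.o.p., all particles of norm at least $r$ are good;
\item the expected number of champions of the initial clans that lie in $\W$ and are not good is negligible.
\end{itemize}

\subsection{Competition within a clan}

Consider a branching of a tame particle at time $\tau=t-u$, at a position $y$ with
\begin{equation}\label{eq:tube}
|y-2\tau\theta|\le t^{2\delta}\sqrt{1+\tau}.
\end{equation}
This condition holds along the path of every straight particle in $\W$. The branching creates two clans, and we give it a score.
\begin{itemize}
\item If $\tau\le t/2$, the score is $(I_1+C_1)(I_2+C_2)$. Here $I_i$ indicates that clan $i$ meets $\W$, and $C_i$ counts its champions in $\W$.
\item If $\tau>t/2$, the score is the number of pairs of champions, one from each clan, whose norms lie in $[r,R]$ and differ by at most $\vartheta_u:=\ell^5\sqrt{(1+u)/t}$.
\end{itemize}
Let $\Sigma$ be the total score.

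\begin{lemma}\label{lem:score}
We have $\E\Sigma\preceq1/D$.
\end{lemma}

\begin{proof}
Write $|y|=2\tau+D-z$, so that $z>-\ell^2$, and put
\[
w=r-|y|-m_u=z-\tfrac32\log\tfrac{1+t}{1+u}-\ell^{2/3}.
\]
Suppose $\tau\le t/2$. By \eqref{eq:reach} and Lemma~\ref{lem:champ}, $\E(I_i+C_i)\preceq\gamma(w)$. So the mean score is $\preceq\gamma(w)^2$.

Suppose $\tau>t/2$. Then $|y|\ge t/2$, and we integrate $\Lambda_{u,y}$ over spheres. The norms of the champions have intensity at most $C(1+u^{-1/2})\gamma(w)$ on $[r,R]$. The mean number of champions with norm in $[r,R]$ is $\preceq\gamma(w)$; for $u\le1$, we see this by counting all members instead. So the mean score is $\preceq\vartheta_u(1+u^{-1/2})\gamma(w)^2$.

Branchings with $z>D/2$ contribute negligibly. Indeed, $\gamma(w)^2\le e^{-z-D/3}$ there, and by \eqref{eq:laplace} the expected sum of $e^{-z}$ over tame particles is at most $t^C$.

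If $z\le D/2$, then \eqref{eq:tube} forces $\tau\ge1$. Project the path on $\hat y$ and use the probability that a Brownian bridge avoids a line. The density of tame particles at $y$ is then at most
\[
J(4\pi\tau)^{-d/2}e^{z-D-(D-z)^2/4\tau}\,\frac{(D+\ell^2)(z+\ell^2)}\tau.
\]
The sphere of radius $|y|$ meets the region \eqref{eq:tube} in area $\preceq\tau^{n/2}$. So the density in $z$ is $\preceq\tau^{-3/2}e^{-D^2/16\tau}(z+\ell^2)e^z$. Also,
\[
\int_{-\ell^2}^\infty(z+\ell^2)e^z\gamma(w)^2\,dz\preceq\Big(\frac t{1+u}\Big)^{3/2}.
\]
Branching occurs at rate $1$, so
\[
\E\Sigma\preceq\int_1^{t/2}\tau^{-3/2}e^{-D^2/16\tau}\,d\tau+\int_0^{t/2}\frac{\vartheta_u(1+u^{-1/2})}{(1+u)^{3/2}}\,du\preceq\frac1D+\frac1{\sqrt t}.\qedhere
\]
\end{proof}

The threshold $\vartheta_u$ comes from the following observation. Let $x$ and $x'$ be good particles of norm at least $r$ that share an ancestor at time $t-u>t/2$. Straightness gives $|x-x'|\le4\ell^2\sqrt{1+u}$. Suppose that $\phi\cdot x'\ge\max\{r,\phi\cdot x\}$ for some $\phi$. Then $|\hat x-\phi|\le C\ell^2/\sqrt t$ by \eqref{eq:cap}, and
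\begin{equation}\label{eq:tie}
|x|-|x'|\le\hat x\cdot(x-x')\le(\hat x-\phi)\cdot(x-x')\le\vartheta_u.
\end{equation}

\subsection{Proof of \eqref{eq:goal2}}

From each initial clan that has exactly one good champion in $\W$, select this champion. The selected points form a Poisson process $\xi\subset\omega$, whose intensity is at most $J\Lambda_{t,0}$.

Suppose an initial clan has two good champions in $\W$. Both are champions of the clans created at their last common branching. If this branching occurs after time $t/2$, their norms differ by at most $\vartheta_u$; this follows from \eqref{eq:tie}, with $\phi$ the direction of the nearer one. So at most $2\Sigma$ good champions in $\W$ are not selected. By Lemma~\ref{lem:score}, the intensity of $\xi$ is within $\preceq1/D$ of $J\Lambda_{t,0}$ in $L^1(\W)$.

Let $\Pi$ be the Poisson process defining $G_t$, dilated by $L/L_*$, where $L_*=2t-\frac12\log(4\pi t)$. By \eqref{eq:density} below and \eqref{eq:exp}, both $J\Lambda_{t,0}$ and the intensity of $\Pi$ equal
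\[
(4\pi t)^{-n/2}e^{L-|x|}\big(1+O(\ell^2/D)\big)\qquad\text{on }\W.
\]
The total mass is $\preceq1$. So we can couple the processes so that $\xi=\Pi\cap\W$ outside an event of probability $\preceq1/D$. By the appendix and \eqref{eq:cap}, w.o.p.\ $h_\Pi=h_{\Pi\cap\W}>r$ on $\Gamma$.

Assume that these events hold, that $\Sigma=0$, and that all particles of norm at least $r$ are good. We claim that $h_\omega=h_\xi$ on $\Gamma$.

Let $x'\in\omega$ be maximal in a direction $\phi\in\Gamma$. Then $\phi\cdot x'\ge h_\xi(\phi)>r$, so $x'\in\W$ by \eqref{eq:cap}. Suppose $x'$ is not a champion of its initial clan. Then some member $x$ has $\hat x'\cdot x>|x'|$, and $x\in\W$ by \eqref{eq:cap} again. Consider the last common branching of $x$ and $x'$.
\begin{itemize}
\item If it occurs by time $t/2$, both new clans meet $\W$, so its score is positive.
\item If it occurs later, \eqref{eq:tie} shows that the farthest members of the two new clans have norms in $[|x'|,|x'|+\vartheta_u]$. They are champions, so the score is again positive.
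\end{itemize}
Both cases contradict $\Sigma=0$. So $x'$ is a good champion in $\W$, and it is selected because $\Sigma=0$. This proves the claim.

Hence $h_\omega=h_\Pi$ on $\Gamma$ outside an event of probability $\preceq1/D$. Since $\Phi$ is invariant under dilations, \eqref{eq:goal2} follows. This completes the proof of Theorem~\ref{thm:local}.

\appendix
\section{The Gaussian polytope}

We prove Lemma~\ref{lem:gauss}. The Poisson process defining $G_t$ has intensity
\begin{equation}\label{eq:density}
(4\pi t)^{-n/2}e^{L_*-|x|}e^{-(|x|-2t)^2/4t}.
\end{equation}
W.o.p.\ it has no point of norm above $L_*+\ell^2/2$. For $0\le w\le t$, each region
\[
\{x:\ |\hat x-\phi|\le t^{-1/2},\ L_*-w\le|x|\le L_*-w+1\}
\]
has mass at least $ce^{w/2}$. So $G_t$ contains the centered ball of radius $L_*-w-C$, outside an event of probability $t^C\exp(-ce^{w/2})$. The number of points outside this ball, in a cone of angular radius $A/\sqrt t$, is Poisson with mean at most $CA^ne^w$.

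Take $w=4\log\ell$ and use \eqref{eq:cap}. W.o.p.\ all normal regions have diameter at most $6\ell/\sqrt t$, and the truncation in $N_\theta$ is inactive. So $F(G_t)=f_k(G_t)$ w.o.p. Moreover, w.o.p.\ $N_\theta(G_t)$ equals the count computed from the points within angle $3\ell^2/\sqrt t$ of $\theta$. This gives the covariance statement.

Next, $f_k(G_t)$ is at most the $d$th power of the number of points outside any open ball contained in $G_t$. We sum over integers $w\le t$ with the Cauchy--Schwarz inequality, and use the total number of points on the remaining event. This gives $\E f_k(G_t)^4\le t^C$. So the means and variances of $F(G_t)$ and $f_k(G_t)$ differ negligibly.

Finally, let $d=2$ and $\lambda=e^t$. Let $\varphi$ be the standard normal density and $\bar\varphi(h)=\int_h^\infty\varphi$. The Mecke and Blaschke--Petkantschin formulas, followed by an integration by parts, give
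\[
\E f_k(G_t)+o(1)=2\sqrt\pi\int\lambda^2\varphi(h)^2e^{-\lambda\bar\varphi(h)}\,dh=2\sqrt\pi\int h\,\lambda\varphi(h)e^{-\lambda\bar\varphi(h)}\,dh.
\]
The last integral is the mean maximum of a Poisson($\lambda$) sample of standard normal variables, which is $\sqrt{2t}+O(\ell/\sqrt t)$. \qed

\end{document}
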